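\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\les}{\lessapprox}
\newcommand{\ges}{\gtrapprox}
\newcommand{\de}{\delta}
\newcommand{\e}{\epsilon}
\newcommand{\lbox}{\underline\dim_{\mathrm{B}}}
\newcommand{\ubox}{\overline\dim_{\mathrm{B}}}
\newcommand{\dimh}{\dim_{\mathrm{H}}}

\begin{document}
\title[Discretized sum-product estimates]{Discretized sum-product estimates: the exponent $4/3$ for differences and ratios}
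\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\subset[1,2]$ be a $(\de,s)$-set with $s\le 1/2$. We prove that $A-A$ or $A/A$ has $\de$-covering number at least $\de^{-4s/3+\e}$, and that $A+A$ or $AA$ has $\de$-covering number at least $\de^{-13s/10+\e}$. Both estimates hold at the given scale and need no regularity. More generally, we improve the bound that follows from the Furstenberg set theorem for every $s<2/3$. We also show that the exponent cannot exceed $3/2$, however small $s$ is.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation}
The cardinality of a set $S$ is $\#S$, and its $\de$-covering number is $N_\de(S)$. We put $e(x)=e^{2\pi ix}$. The inequality $X\lesssim Y$ stands for $X\le CY$ with $C$ independent of $\de$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. If $X\lesssim_\upsilon\de^{-\upsilon}Y$ for all $\upsilon>0$, we write $X\les Y$.

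\begin{definition}
A nonempty bounded set $A\subset\R^d$ is a $(\de,s,C)$-set if $N_\de(A\cap B)\le Cr^sN_\de(A)$ for all balls $B$ of radius $r\ge\de$. It is a $(\de,s,C)$-KT (Katz--Tao) set if $N_\de(A\cap B)\le C(r/\de)^s$ for all such balls. We omit $C$ when $C\sim1$. The same terms apply to families of $\de$-squares, and to families of $\de$-tubes through their slopes and intercepts.
\end{definition}

\subsection{Sum-product problems}
Katz and Tao \cite{KT} asked whether a $(\de,1/2)$-set with about $\de^{-1/2}$ elements must grow by a power of $\de^{-1}$ under addition or multiplication. Bourgain \cite{Bo} proved that it must, and the question became how large the growth is. The sharp Furstenberg set estimate of Ren and Wang \cite{RW}, inserted in the argument of Elekes \cite{El}, gives
\begin{equation}\label{elekes}
N_\de(A+A)\,N_\de(AA)\ge\de^{-\min\{5s/2,\,1+s\}+\e}
\end{equation}
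for $(\de,s)$-sets $A\subset[1,2]$, and likewise for differences and ratios. For $s\ge2/3$ this goes back to Fu and Ren \cite{FR}, and it is optimal by \cite[Proposition 4.2]{MO}. Our main result improves \eqref{elekes} for all the remaining values of $s$.

\begin{theorem}\label{main}
Let $0<s\le2/3$ and $\e>0$. There are $\eta,\de_0>0$ such that for $0<\de<\de_0$, every $(\de,s,\de^{-\eta})$-set $A\subset[1,2]$ satisfies
\begin{align}
N_\de(A-A)\,N_\de(A/A)&\ge\de^{-\min\{\frac{8s}3,\,\frac{6s+1}3\}+\e},\label{diffratio}\\
N_\de(A+A)\,N_\de(AA)&\ge\de^{-\min\{\frac{13s}5,\,\frac{11s+1}5\}+\e}.\label{sumprod}
\end{align}
Inequality \eqref{sumprod} also holds for the pairs $(A+A,A/A)$ and $(A-A,AA)$.
\end{theorem}

For $s\le1/2$, the exponent $5/4$ for the larger of the two sets thus becomes $13/10$ for sums and products, and $4/3$ for differences and ratios. The latter is the exponent in Solymosi's sum-product theorem for finite sets \cite{So}. In terms of dimension we obtain the following.

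\begin{corollary}\label{dim}
Let $A\subset[1,2]$ and $0<s=\dimh A\le2/3$. Then
\begin{align*}
\lbox\big((A-A)\times(A/A)\big)&\ge\min\{8s/3,\,(6s+1)/3\},\\
\lbox\big((A+A)\times AA\big)&\ge\min\{13s/5,\,(11s+1)/5\}.
\end{align*}
The second bound also holds for $(A+A)\times(A/A)$ and $(A-A)\times AA$.
\end{corollary}

The closest earlier results allow the two sets to be measured at different scales. For $s\le1/2$, Demeter and O'Regan \cite{DO} showed that
$$\max\{\ubox(A+A),\lbox(A/A)\}\ge43s/34.$$
Cushman and O'Regan \cite{CO} proved estimates of the same type, with $29s/23$ for sums and products and $33s/26$ for differences and products. These arguments leave \eqref{elekes} unchanged. Since $\lbox(X\times Y)\le\lbox X+\ubox Y$, Corollary \ref{dim} improves all three. Sum-product estimates are also known for Ahlfors regular and for spread-out sets \cite{OR,OS,CSWZ}. A general $(\de,s)$-set has neither property.

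It is asked in \cite{CO} whether growth with exponent $2$ should be expected when $s$ is small. At a fixed scale the answer is negative.

\begin{proposition}\label{example}
For $0<s\le1/2$ and all small $\de$ there is a $(\de,s)$-set $A\subset[1,2]$ with $N_\de(A)\sim\de^{-s}$ such that each of $A+A$, $A-A$, $AA$, $A/A$ has $\de$-covering number $\lesssim\de^{-3s/2}$.
\end{proposition}

So for $s\le1/2$ the optimal exponent lies in $[4/3,3/2]$ for differences and ratios, and in $[13/10,3/2]$ for sums and products. We do not determine it, and we do not reach $4/3$ for sums.

\subsection{Energy estimates}
For a finite set $S\subset\R^2$, let $\E_{3,\de}(S)$ be the number of $(p_1,\dots,p_6)\in S^6$ such that both coordinates of $p_1+p_2+p_3-p_4-p_5-p_6$ lie in $[-\de,\de]$. The proof of Theorem \ref{main} requires the following estimate for the graph of the logarithm.

\begin{theorem}\label{energy}
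Let $0<s\le1$, and let $f\in C^2([1,2])$ have nowhere vanishing second derivative. If $A\subset[1,2]$ is a $\de$-separated $(\de,s)$-KT set, then
$$\E_{3,\de}\big(\{(a,f(a)):a\in A\}\big)\les\de^{-\kappa},\qquad\kappa=\max\{3s,5s-1\}.$$
\end{theorem}

This is the energy form of the $L^6$ estimate conjectured by Orponen \cite{O}, see \cite[Conjecture 1.7]{DO}. The range $s\ge2/3$ is treated in \cite{OPP,Yi}. For smaller $s$, the papers \cite{DO,OWY} give the exponent $7s/2$, with which our argument would only return \eqref{elekes}. We therefore prove Theorem \ref{energy} in full in Section \ref{sec:energy}.

As in the work of Demeter and Wang \cite{DW}, we apply Furstenberg estimates to wave packets. We use them only on short ranges of scales, and select the position and the angular scale by minimizing an entropy functional. Minimality then supplies the non-concentration hypotheses. Multi-parameter branching functions of point-line pairs, which underlie this functional, were introduced by Cohen, Pohoata and Zakharov \cite{CPZ}.

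The passage from energies to sumsets follows a discrete model. Cushman, Demeter and Wu \cite{CDW} proved the analogue of Theorem \ref{energy} for exact solutions, and deduced the exponents $5/3$ and $8/5$ for difference sets and sumsets of convex sequences. Here we must treat addition and multiplication simultaneously. We show that for a large subset of $A$, the additive and multiplicative versions of each of two energies cannot both be large. One of these statements comes from Theorem \ref{energy}, and the other from the quasi-product incidence theorem of \cite{DO}. Non-concentration is needed only for $A$, and never for its sumset or ratio set. This is why the argument works at a single scale.

\section{Auxiliary results}

\subsection{Incidence estimates}
We use two known incidence theorems. The first is the discretized Furstenberg set theorem.

\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{RW}
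Let $0<\beta\le1$, $0<d\le2$ and $\e>0$. There is $\eta>0$ such that the following holds for small $\Delta$. Let $\cP$ be a $(\Delta,d,\Delta^{-\eta})$-set of $\Delta$-squares in $[0,1]^2$. For each $p\in\cP$, let $\T(p)$ be a $(\Delta,\beta,\Delta^{-\eta})$-set consisting of $\sim n$ distinct $\Delta$-tubes that meet $p$. Then $\bigcup_p\T(p)$ contains at least
$$n\,\Delta^{-\min\{d,\frac{d+\beta}2,1\}+\e}$$
distinct tubes.
\end{theorem}

The second is the case $d=s$ of \cite[Theorem 1.3]{DO}. Its hypothesis on the shading is met because $s\le\min\{2s,2-2s\}$.

\begin{theorem}\label{DO}
Let $0<s\le2/3$. Let $\T$ be a family of $\de$-tubes whose directions form a $(\de,s)$-KT set, and whose members in each direction form a $(\de,s)$-KT set. For $T\in\T$, let $Y(T)$ be a $(\de,s)$-KT set of $\de$-squares meeting $T$, all in a fixed bounded region. Then
$$\sum_{T\in\T}\#Y(T)\les(\de^{-2s}\#\T)^{1/3}\Big(\#\bigcup_{T\in\T}Y(T)\Big)^{2/3}.$$
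\end{theorem}

\subsection{Properties of discretized sets}
The next lemma is the discrete Frostman lemma \cite[Lemma 3.13]{FO}. Its second case follows from the first, applied to the $\de$-neighborhood of $A$.

\begin{lemma}\label{frostman}
Let $0<s\le1$ and $A\subset[1,2]$. Assume that $A$ has $s$-dimensional Hausdorff content at least $1/C$, or that $A$ is a $(\de,s,C)$-set. Then $A$ contains a $\de$-separated $(\de,s)$-KT set with $\gtrsim C^{-1}\de^{-s}$ elements.
\end{lemma}

\begin{lemma}\label{uniform}
Consider $n$ maps defined on a finite set $\cI$, and put $\rho=(1+\log_2\#\cI)^{-n}$. There is a subset with at least $\rho\#\cI/2$ elements on which, for each map, the sizes of the nonempty fibers agree up to a factor $4n/\rho$.
\end{lemma}
\begin{proof}
By pigeonholing there are numbers $q_1,\dots,q_n$ and at least $\rho\#\cI$ elements whose fiber under the $i$th map has size in $[q_i,2q_i)$, for all $i$. On these elements the $i$th map takes at most $\#\cI/q_i$ values. As long as some fiber of some $i$th map is nonempty with fewer than $\rho q_i/(2n)$ surviving elements, delete it. At most $\rho\#\cI/2$ elements are deleted in total.
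\end{proof}

\subsection{Two energies}
For a finite set $X\subset\Z$ define
\begin{align*}
U(X)&=\#\{(x_1,\dots,x_6)\in X^6:\ x_1-x_2=x_3-x_4=x_5-x_6\},\\
V(X)&=\#\{(x_1,\dots,x_6)\in X^6:\ x_1+x_2+x_3=x_4+x_5+x_6\}.
\end{align*}
Let $r_X(d)$ be the number of representations of $d$ as a difference of two elements of $X$, so that $U(X)=\sum_dr_X(d)^3$. The following counting argument belongs to the higher energy method of Schoen and Shkredov \cite{SS}; see also \cite{MRSS,OSS,CDW}.

\begin{lemma}\label{triangle}
If $n=\#X$, then
\begin{align}
n^{12}&\lesssim\#(X-X)^3\,U(X)V(X),\label{tri1}\\
n^{18}&\lesssim\log^3(2n)\,\#(X\pm X)^5\,U(X)^2V(X).\label{tri2}
\end{align}
\end{lemma}
\begin{proof}
Write $U=U(X)$ and $V=V(X)$. Call $d$ popular if $r_X(d)\ge n^2/(10\#(X-X))$. At most $n^2/10$ pairs have an unpopular difference. So for at least $7n^3/10$ triples $(x,y,z)$, all of $x-y$, $y-z$, $x-z$ are popular. The squares of the fiber sizes of the map $(x,y,z)\mapsto(x-y,y-z)$ add up to $U$. By Cauchy--Schwarz, these triples have $\gtrsim n^6/U$ distinct images. Since
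$$V=\sum_{d_1,d_2}r_X(d_1)r_X(d_2)r_X(d_1+d_2),$$
we get \eqref{tri1}. H\"older's inequality gives $n^6\le\#(X-X)^2U$, and \eqref{tri2} follows for the minus sign.

Now let $\Sigma=\#(X+X)$, and call a sum popular if it has at least $n^2/(20\Sigma)$ representations. Let $X_0$ consist of those $x\in X$ for which $x+z$ is popular for at least $3n/4$ elements $z\in X$. Then $\#X_0\ge4n/5$, so $\sum_dr_{X_0}(d)^2\gtrsim n^4/\Sigma$. Choose $q$ and a set $\cD$ on which $r_{X_0}\sim q$, with
$$q^2\#\cD\gtrsim\frac{n^4}{\Sigma\log(2n)}.$$
There are $\gtrsim nq\#\cD$ triples $(x,x',z)\in X_0^2\times X$ with $x-x'\in\cD$ and with $x+z$, $x'+z$ popular. As before, they have $\gtrsim(nq\#\cD)^2/U$ distinct images $(x+z,x'+z)$. For each image, we choose a representation of each of the two sums and a representation of their difference. Different choices give different sextuples counted by $V$. Hence
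$$V\gtrsim\frac{(nq\#\cD)^2}{U}\Big(\frac{n^2}{\Sigma}\Big)^2q.$$
Together with $U\gtrsim q^3\#\cD$, this gives $U^2V\gtrsim n^6(q^2\#\cD)^3/\Sigma^2$, which proves \eqref{tri2}.
\end{proof}

\section{Energy estimates for curves}\label{sec:energy}

This section proves Theorem \ref{energy}. After multiplying $f$ by a constant and adding a linear function, we may assume $0\le f'<1$. Put
$$F(x,y)=\sum_{a\in A}e(xa+yf(a)).$$
Integrating $|F|^6$ against a nonnegative bump function with nonnegative Fourier transform, we see that it suffices to prove
\begin{equation}\label{L6}
R^{-2}\int_{[-R,R]^2}|F|^6\le R^{\kappa+o(1)},\qquad R=\de^{-1},
\end{equation}
along an arbitrary sequence of scales $\de\to0$ and sets $A$. We are free to pass to subsequences.

Let $m$ be an integer that tends to infinity along the sequence. In this section implicit constants may depend on $m$. We let $m$ grow so slowly that the factors of the form $(C_m\log R)^{C_m}$ which occur below are $R^{o(1)}$. Increasing $R$ by a factor at most $2^m$, we assume that $R=D^m$, where $D$ is a power of two. Note that $D=R^{o(1)}$. Since $f'$ is bi-Lipschitz,
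\begin{equation}\label{KT}
\#\{a\in A:f'(a)\in\theta\}\le R^{s(1-t)+o(1)}
\end{equation}
for each interval $\theta$ of length $R^{-t}$, $0\le t\le1$.

\subsection{Arcs and tiles}
An \emph{arc} of generation $j\in\{0,\dots,m\}$ is an interval $\theta=[\omega_\theta,\omega_\theta+D^{-j})$, with $\omega_\theta\in D^{-j}\Z$, that meets $f'(A)$. Its \emph{children} are the arcs of generation $j+1$ inside it. Let $F_\theta$ be the part of $F$ with $f'(a)\in\theta$. We associate with $\theta$ the coordinates and the norm
$$z_1=D^{-j}(x+\omega_\theta y),\qquad z_2=D^{-2j}y,\qquad\|(x,y)\|_\theta=|z_1|+|z_2|.$$
A \emph{$\theta$-tile} is a unit lattice square in these coordinates. A \emph{row} is a union of $D$ tiles of the form $[iD,(i+1)D)\times[i',i'+1)$, with $i,i'\in\Z$. Define
$$\cM_\theta g(\xi)=\sup_{\zeta\in\R^2}\frac{|g(\xi+\zeta)|}{(1+\|\zeta\|_\theta)^{2(m-j)}},\qquad S_\theta=1+\cM_\theta F_\theta.$$
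Each of these functions has comparable values on any set of bounded $\|\cdot\|_\theta$-diameter.

\begin{lemma}\label{onestep}
Let $\theta$ have generation $j<m$. We can assign to each $\theta$-tile $\tau$ a nonempty family $\cC(\tau)$ of children of $\theta$ and a number $h(\tau)\ge1$ such that
\begin{enumerate}
\item $S_{\theta'}\sim h(\tau)$ on $\tau$, for each $\theta'\in\cC(\tau)$;
\item $S_\theta\lesssim(\log R)\,\#\cC(\tau)\,h(\tau)$ on $\tau$;
\item for each row $W$,
$$\sum_{\tau\subset W}\frac{\sup_\tau S_\theta^2}{\#\cC(\tau)\,h(\tau)^2}\lesssim D\log^3R.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a row $W$, and translate the coordinates $z$ so that $W$ is centered at the origin. For a child $\theta'$ we have $\|\cdot\|_{\theta'}\le2D^{-1}\|\cdot\|_\theta$. Thus $S_{\theta'}$ has comparable values on $W$, and $\cM_\theta F_{\theta'}\le S_{\theta'}$.

Sort the children into $O(\log R)$ classes $\cC$ according to the dyadic size $h$ of $S_{\theta'}$ at the center of $W$, and put $F_\cC=\sum_{\theta'\in\cC}F_{\theta'}$. For $\tau\subset W$, let $\cC(\tau)$ be a class that maximizes $\cM_\theta F_\cC$ at the center of $\tau$, and let $h(\tau)$ be the corresponding size. Then
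\begin{equation}\label{bestclass}
S_\theta\lesssim(\log R)(1+\cM_\theta F_{\cC(\tau)})\quad\text{on }\tau,
\end{equation}
and (1), (2) follow.

For (3), fix a class $\cC$ with size $h$. Write $E=2(m-j)$ and $\varrho(z)=1+|z_1|/D+|z_2|$. In the coordinates $z$ the frequencies of $F_\theta$ are
$$\big(D^ja,\ D^{2j}(f(a)-\omega_\theta a)\big),$$
and they lie in a ball of radius $O(1)$. Reproducing $F_\cC$ by convolution with a Schwartz function gives
$$\cM_\theta F_\cC(z)^2\lesssim\int|F_\cC(z')|^2(1+|z-z'|)^{-2E}dz'.$$
Summing over the tiles of $W$, we get
$$\sum_{\tau\subset W}\sup_\tau(\cM_\theta F_\cC)^2\lesssim\int|F_\cC|^2\varrho^{1-2E}dz.$$
The first coordinates of the frequencies of different children lie in boundedly overlapping intervals of length $\sim1/D$. For fixed $z_2$, the $F_{\theta'}$ are therefore almost orthogonal on each $z_1$-interval of length $D$, with respect to a Schwartz weight adapted to that interval. Moreover, $|F_{\theta'}|\lesssim h\varrho^{E-2}$ for $\theta'\in\cC$, by the definition of $S_{\theta'}$. The last integral is consequently
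$$\lesssim\#\cC\,h^2\int\varrho^{-3}dz\lesssim D\,\#\cC\,h^2.$$
Since $h\ge1$, part (3) follows from \eqref{bestclass} by summing over the classes.
\end{proof}

Let $\theta_0=[0,1)$. Choose $\lambda\ge1$ and $\Omega\subset\Z^2\cap[-R,R]^2$ such that $S_{\theta_0}\sim\lambda$ on $\Omega$ and
\begin{equation}\label{level}
\int_{[-R,R]^2}|F|^6\le R^{o(1)}\lambda^6\#\Omega.
\end{equation}
A \emph{path} for $\xi\in\Omega$ is a chain of arcs $\theta_0\supset\dots\supset\theta_m$ with $\theta_{j+1}\in\cC(\tau_j)$, where $\tau_j$ is the $\theta_j$-tile containing $\xi$. We identify the path with the number $\omega=\omega_{\theta_m}$.

For each $\xi$, the weights $\prod_j\#\cC(\tau_j)^{-1}$ of its paths add up to $1$. By pigeonholing, there are dyadic numbers $b_j,h_j$ and a set $\cI$ of pairs $(\xi,\omega)$ for which $b_j\le\#\cC(\tau_j)<2b_j$ and $S_{\theta_j}(\xi)\sim h_j$, with
\begin{equation}\label{sizeI}
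\#\cI\ge R^{-o(1)}\#\Omega\prod_{j<m}b_j.
\end{equation}
Here $h_0\sim\lambda$ and $h_m=R^{o(1)}$. Set
$$k_j=\min\Big\{b_j,\ \max\Big\{1,\frac{h_j^2}{b_jh_{j+1}^2}\Big\}\Big\}.$$
Parts (1) and (2) of Lemma \ref{onestep} give $h_j^2\lesssim(\log R)^2k_jb_jh_{j+1}^2$, whence
\begin{equation}\label{amplitude}
\lambda^2\le R^{o(1)}\prod_{j<m}k_jb_j.
\end{equation}
Part (3) shows that for each arc $\theta_j$ and each of its rows $W$,
\begin{equation}\label{fewtiles}
\#\{\tau_j\subset W\text{ arising from pairs in }\cI\}\lesssim(\log R)^3D/k_j.
\end{equation}

\subsection{Entropies}
Let $(\xi,\omega)\in\cI$, and write $\xi=(x,y)$ and $L=x+\omega y$. All scale parameters below are understood to be rounded down to multiples of $1/m$. Let $\omega_t$ be $\omega$ rounded down to a multiple of $R^{-t}$, and let $[z]_u=\lfloor R^{-u}z\rfloor$. For $u,t\ge0$ with $u+t\le1$ put
$$X(u,t)=\big(\omega_t,\ [x+\omega_ty]_u,\ [y]_{u+t}\big).$$
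This records an arc of length $R^{-t}$, and an $R^u\times R^{u+t}$ box that contains $\xi$ and has the corresponding orientation.

Apply Lemma \ref{uniform} to all tuples of the variables $\omega_t$ and $X(u,t)$. Their number depends only on $m$, so \eqref{sizeI} survives. We keep the name $\cI$ for the resulting subset and give it the uniform probability measure.

For a tuple $Z$ of boundedly many of the variables $\xi$, $\omega_t$, $[L]_u$, $[y]_v$, $X(u,t)$, divide the Shannon entropy of $Z$ by $\log R$. Up to an error $o(1)$, the result is a Lipschitz function of the parameters, uniformly along the sequence. After passing to a subsequence it converges uniformly to a Lipschitz limit $H(Z)$. Conditional entropy $H(Z|Z')$ and mutual information $I(Z;Z'|Z'')$ are defined from $H$ as usual, and they obey the usual inequalities. We may also assume that the limits
$$B(u)=\lim\sum_{j<mu}\log_Rb_j,\qquad K(u)=\lim\sum_{j<mu}\log_Rk_j$$
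exist. They are Lipschitz, and $0\le K'\le B'\le1$ almost everywhere.

Given $\xi$ and $\theta_j$, there are fewer than $2b_j$ choices for $\theta_{j+1}$. In view of \eqref{sizeI}, the chain rule forces
\begin{equation}\label{B}
H(\xi)=\lim\log_R\#\Omega,\qquad H(\omega_t|\xi)=B(t).
\end{equation}
By \eqref{level} and \eqref{amplitude}, inequality \eqref{L6} will follow from
\begin{equation}\label{goal}
H(\xi)+3K(1)+3B(1)\le2+\kappa.
\end{equation}

We say that $Z$ \emph{determines} $Z'$ if $H(Z'|Z)=0$. Changing the slope by a known amount of size at most $R^{-t}$, when $y$ is known to within $R^{u+t}$, changes $x+\omega y$ by an amount that is known to within $R^u$. This gives the following three facts.
\begin{itemize}
\item[(D1)] $X(u,t)$ determines $X(u',t')$ if $t'\le t$ and $u'+t'\ge u+t$.
\item[(D2)] $(X(u,t),\omega_{t'})$ determines $X(u',t')$ if $t'\ge t$ and $u'\ge u$.
\item[(D3)] $(X(u,t),\omega)$ and $([L]_u,[y]_{u+t},\omega)$ determine each other.
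\end{itemize}
Define $N(u)=u-K(u)$, $G(u,t)=H(\omega|X(u,t))$, and
$$M(v)=H(\xi|\omega)-H\big([L]_{v/2},[y]_v\,\big|\,\omega\big)-N(v/2),\qquad0\le v\le1.$$
The function $M$ is Lipschitz and $M(0)=0$. It measures how many points of $\Omega$ are lined up along a wave packet.

\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}
\item If $u\le u'\le1$ and $v\le\min\{1,2u\}$, then
$$H\big([L]_u\,\big|\,[L]_{u'},[y]_v,\omega\big)\le N(u')-N(u).$$
\item $H(\xi|\omega)\le M(1)+N(1)$.
\item If $w\ge0$ and $v+w\le\min\{1,2u\}$, then
$$M(v+w)-M(v)\le H\big([y]_v\,\big|\,[y]_{v+w},[L]_u,\omega\big)\le w.$$
\item If $t'\ge t$, then $G(u,t)-G(u,t')\le H(\omega_{t'}|X(u,t))$.
\item If $u\le u^*\le u+w$, $u^*+t^*=u+t+w\le1$ and $t^*\le u^*$, then
\begin{multline*}
I\big(X(u,t);X(u^*,t^*)\,\big|\,X(u+w,t)\big)\\
\le G(u+w,t)-G(u,t)+N(u+w)-N(u^*).
\end{multline*}
\end{enumerate}
\end{lemma}
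\begin{proof}
(1) Suppose that we know $\omega$, that we know $y$ to within $D^{2j}$, and that we know $L$ to within $D^{j+1}$. Then there are $O(1)$ possible rows containing $\tau_j$. By \eqref{fewtiles}, $L$ lies in one of $O((\log R)^3D/k_j)$ intervals of length $D^j$. Multiply these bounds over $mu\le j<mu'$.

(2) Use (1) with $u=1/2$ and $u'=v=1$, noting that $[L]_1$ and $[y]_1$ take $O(1)$ values.

(3) Put $u'=(v+w)/2\le u$. By the chain rule, $M(v+w)-M(v)$ equals
$$H\big([y]_v\,\big|\,[y]_{v+w},[L]_{u'},\omega\big)+H\big([L]_{v/2}\,\big|\,[L]_{u'},[y]_v,\omega\big)-\big(N(u')-N(v/2)\big).$$
The last two terms have a nonpositive sum by (1). The first can only increase when $u'$ is replaced with $u$.

(4) By (D2), $G(u,t')\ge H(\omega|X(u,t),\omega_{t'})=G(u,t)-H(\omega_{t'}|X(u,t))$.

(5) Call the three variables $p,\ell,Q$, in the order written. Then
$$I(p;\ell|Q)\le I(p;\omega|Q)+H(\ell|Q,\omega).$$
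The first term equals $G(u+w,t)-G(u,t)$ by (D1). By (D3) the second is $H([L]_{u^*}|[L]_{u+w},[y]_{u^*+t^*},\omega)$, to which (1) applies.
\end{proof}

\subsection{A local incidence estimate}
Write
$$i(u,t,w)=I\big(X(u,t);X(u,t+w)\,\big|\,X(u+w,t)\big).$$

\begin{lemma}\label{local}
Let $0\le t<u$ and $v=u+t<1$. Assume that $M'(v)$ exists and is positive, and that for some $0<\beta\le1$
$$\liminf_{w\to0^+}\frac{H(\omega_{t+w}|X(u,t))}{w}\ge\beta.$$
Then
$$\limsup_{w\to0^+}\frac{i(u,t,w)}{w}\ge\min\{1,M'(v)+\beta\}.$$
\end{lemma}
\begin{proof}
Let $0<w<\min\{u-t,1-v\}$, and put $p=X(u,t)$, $\ell=X(u,t+w)$, $Q=X(u+w,t)$ and $P(w)=H(p|Q)$. Each of $p$ and $\ell$ determines $Q$, so
$$i(u,t,w)=P(w)-H(p|\ell)=H(\ell|Q)-H(\ell|p).$$
By (D3) and Lemma \ref{basic}(3), $H(p|\ell)\ge H(p|\ell,\omega)\ge M(v+w)-M(v)$. Hence
\begin{equation}\label{iupper}
0\le i(u,t,w)\le P(w)-\big(M(v+w)-M(v)\big).
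\end{equation}
In particular $d=\limsup_{w\to0^+}P(w)/w$ lies in $(0,2]$.

Fix $\e>0$. Let $0<\eta<\e$ be so small that Theorem \ref{RW} holds for $\beta,d,\e$ with $3\eta$ in place of $\eta$. There are arbitrarily small $w$ such that $P(w)\ge(d-\eta)w$ and
\begin{equation}\label{window}
P(r)\le(d+\eta)r,\qquad H(\omega_{t+r}|p)\ge(\beta-\eta)r\qquad(0\le r\le w).
\end{equation}
Fix such a $w$, take $R$ large, and put $\Delta=R^{-w}$.

Fix a value of $Q$. Map its box onto the unit square, by translating and dilating the coordinates $x+\omega_ty$ and $y$, and call the new coordinates $(z_1,z_2)$. The values of $p$ become $\Delta$-squares. A value of $\ell$ specifies the slope $\sigma=R^t(\omega_{t+w}-\omega_t)\in\Delta\Z\cap[0,1)$, and an interval of length $\Delta$ containing $z_1+\sigma z_2$. So the values of $\ell$ become distinct $\Delta$-tubes. Let $\T(p)$ consist of the tubes that occur together with the square $p$ in $\cI$. They all meet $p$.

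By the uniformity of $\cI$, there are $R^{P(w)+o(1)}$ squares, and at most $R^{P(r)+o(1)}$ of them lie in a ball of radius $\Delta R^r$. Also, $\#\T(p)=R^{H(\ell|p)+o(1)}$. The proportion of tubes in $\T(p)$ with slope in a given interval of length $R^{-r}$ is at most $R^{-H(\omega_{t+r}|p)+o(1)}$. These statements remain true after we trim the families $\T(p)$ to the size of the smallest one.

By \eqref{window}, the squares form a $(\Delta,d,\Delta^{-3\eta})$-set and each $\T(p)$ is a $(\Delta,\beta,\Delta^{-3\eta})$-set. The total number of tubes is at most $R^{H(\ell|Q)+o(1)}$. Theorem \ref{RW} now yields
$$i(u,t,w)\ge\Big(\min\Big\{d,\frac{d+\beta}2,1\Big\}-\e\Big)w.$$
Let $\e$ and $w$ tend to zero, and let $i_0$ be a limit point of $i(u,t,w)/w$. Using \eqref{iupper},
$$\min\Big\{d,\frac{d+\beta}2,1\Big\}\le i_0\le d-M'(v)<d.$$
So either $i_0\ge1$, or $2i_0\ge d+\beta\ge i_0+M'(v)+\beta$. The lemma follows.
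\end{proof}

\subsection{Proof of Theorem \ref{energy}}
It remains to verify \eqref{goal}.

\medskip\noindent
Step 1. (The functional) Fix a small $\gamma>0$. For $\gamma\le u\le1$ put
$$K_\gamma(u)=\int_\gamma^u\min\{K'(r),K'(r-\gamma)\}\,dr.$$
Since translation is continuous in $L^1$, we have $\sup_{[\gamma,1]}|K_\gamma-K|\to0$ as $\gamma\to0$. For $u\le u'$,
\begin{equation}\label{Kgamma}
K_\gamma(u')-K_\gamma(u)\le\min\{K(u')-K(u),\ B(u'-\gamma)-B(u-\gamma)\}.
\end{equation}
Call $(u,t)$ \emph{admissible} if $0\le t\le u-\gamma$ and $u+t\le1$. Define
$$\Phi(u,t)=K_\gamma(u)-G(u,t),\qquad\phi(v)=\min_{\substack{(u,t)\text{ admissible}\\u+t=v}}\Phi(u,t),\qquad\gamma\le v\le1.$$
Finally let $\psi(v)=\phi(v)-v/2$ and $\psi_*(v)=\min_{[\gamma,v]}\psi$. All these functions are Lipschitz.

\medskip\noindent
Step 2. (Short ranges of scales) We claim that if $M$ and $\phi$ are differentiable at $v\in(\gamma,1)$ and $M'(v)>0$, then
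\begin{equation}\label{claim1}
M'(v)\le1-2\phi'(v)=-2\psi'(v).
\end{equation}
Since $M'\le1$, we may assume that $\beta=\phi'(v)$ is positive. Let $(u,t)$ attain the minimum $\phi(v)$, and let $w>0$ be small. As $(u+w,t)$ is admissible,
\begin{equation}\label{horizontal}
\Phi(u+w,t)-\Phi(u,t)\ge\phi(v+w)-\phi(v)=(\beta+o(1))w.
\end{equation}
Lemma \ref{basic}(5) with $u^*=u$ and \eqref{Kgamma} then give $i(u,t,w)\le(1-\beta+o(1))w$. In particular $\beta\le1$.

We next check that
$$H(\omega_{t+w}|X(u,t))\ge\phi(v+w)-\phi(v).$$
If $t<u-\gamma$, then $(u,t+w)$ is admissible, and this follows from Lemma \ref{basic}(4). If $t=u-\gamma$, then by \eqref{B} and \eqref{Kgamma} the left side is at least
$$H(\omega_{t+w}|\omega_t,\xi)=B(t+w)-B(t)\ge K_\gamma(u+w)-K_\gamma(u).$$
This is at least the left side of \eqref{horizontal}, because $G$ is nondecreasing in $u$.

Lemma \ref{local} now shows that $\min\{1,M'(v)+\beta\}\le1-\beta$, which implies \eqref{claim1}.

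\medskip\noindent
Step 3. (Long ranges of scales) We claim that for almost every $v'\in(\gamma,1)$,
\begin{equation}\label{claim2}
M'(v')>0\quad\Longrightarrow\quad\psi(v')=\psi_*(v').
\end{equation}
Let $J(u,t)=H(X(u,t))$. By the theorems of Rademacher and Fubini, we may assume that $J$ is differentiable at almost every point of the segment $\{u+t=v'\}$. Assume $M'(v')>0$.

Choose $v\in[\gamma,v']$ with $\psi(v)=\psi_*(v')$, and choose $(u,t)$ attaining $\phi(v)$. We may assume that $w=v'-v$ is positive. Put
$$u^*=\max\{u,(v'+\gamma)/2\},\qquad t^*=v'-u^*,\qquad p=X(u,t).$$
Then $(u^*,t^*)$ is admissible and $t<t^*\le t+w$. For $t\le r\le t^*$, consider the nondecreasing Lipschitz functions
$$b(r)=H(\omega_r|p),\qquad g(r)=J(v'-r,r).$$
Note that $b(t)=0$ and $b'\le1$.

Let $r\in(t,t^*)$ be such that $b$ is differentiable at $r$ and $J$ is differentiable at $(v'-r,r)$. By (D2), for small $\rho>0$,
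$$H\big(\omega_{r+\rho}\,\big|\,X(v'-r,r)\big)\ge H(\omega_{r+\rho}|p,\omega_r)=b(r+\rho)-b(r).$$
Consequently, by (D1) and (D2),
\begin{align*}
i(v'-r,r,\rho)&=J(v'-r,r+\rho)-J(v'-r+\rho,r)-H\big(\omega_{r+\rho}\,\big|\,X(v'-r,r)\big)\\
&\le\big(g'(r)-b'(r)+o(1)\big)\rho.
\end{align*}
If $b'(r)>0$, then Lemma \ref{local} with $\beta=b'(r)$ gives $g'(r)\ge2b'(r)$. This inequality is trivial if $b'(r)=0$. Integrating it in $r$, we obtain
$$b(t^*)\le g(t^*)-g(t)-b(t^*)=I\big(p;X(u^*,t^*)\,\big|\,X(u+w,t)\big).$$
Since $u+w-u^*=t^*-t$, Lemma \ref{basic}(5) and \eqref{Kgamma} lead to
\begin{equation}\label{bupper}
b(t^*)\le(t^*-t)-\big(\Phi(u+w,t)-\Phi(u,t)\big)+K_\gamma(u^*)-K_\gamma(u).
\end{equation}

For a lower bound, let $t_1=\min\{t+w,u-\gamma\}$. The point $(u,t_1)$ is admissible and $v\le u+t_1\le v'$. By Lemma \ref{basic}(4) and the choice of $v$,
$$b(t_1)\ge\phi(u+t_1)-\phi(v)\ge(t_1-t)/2.$$
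If $u^*=u$, then $t^*=t_1=t+w$. Otherwise $t_1=u-\gamma$, $t^*=u^*-\gamma$ and $t^*-t=(t_1-t+w)/2$. In that case \eqref{B} and \eqref{Kgamma} give
$$b(t^*)-b(t_1)\ge B(t^*)-B(t_1)\ge K_\gamma(u^*)-K_\gamma(u).$$
In both cases,
$$b(t^*)\ge(t^*-t)-w/2+K_\gamma(u^*)-K_\gamma(u).$$
Comparing this with \eqref{bupper}, we find
$$\phi(v')-\phi(v)\le\Phi(u+w,t)-\Phi(u,t)\le w/2.$$
Thus $\psi(v')\le\psi(v)$, which proves \eqref{claim2}.

\medskip\noindent
Step 4. (Conclusion) We have $\psi'=\psi_*'$ almost everywhere on $\{\psi=\psi_*\}$, and $\psi_*$ is nonincreasing. So \eqref{claim1} and \eqref{claim2} show that $M'\le-2\psi_*'$ almost everywhere. Therefore
\begin{equation}\label{integrated}
M(1)-M(\gamma)\le2\psi(\gamma)-2\min_{[\gamma,1]}\psi.
\end{equation}
As $\gamma\to0$, we have $M(\gamma)\to0$ and $\psi(\gamma)\to-G(0,0)=-B(1)$. By \eqref{KT},
$$G(u,t)\le s(1-t),\qquad K(1)-K(u)\le B(1)-B(u)\le s(1-u).$$
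Hence $K(u)-G(u,t)\ge K(1)-2s+s(u+t)$. Letting $\gamma\to0$ in \eqref{integrated}, we get
$$M(1)\le4s+\max\{1-2s,0\}-2K(1)-2B(1).$$
Finally, $H(\omega)\le s$, so by Lemma \ref{basic}(2)
\begin{align*}
H(\xi)&=H(\xi|\omega)+H(\omega)-B(1)\le M(1)+1-K(1)+s-B(1)\\
&\le1+5s+\max\{1-2s,0\}-3K(1)-3B(1).
\end{align*}
This is \eqref{goal}, and Theorem \ref{energy} is proved.\qed

\section{Sum-product problems}

\subsection{Proof of Theorem \ref{main}}

\subsubsection{Pre-processing}
Implicit constants may now depend on $\eta$. By Lemma \ref{frostman}, we may assume that $A$ is a $\de$-separated $(\de,s)$-KT set with $\#A\gtrsim\de^{-s+\eta}$. The maps
$$\pi_1(a)=\lfloor4a/\de\rfloor,\qquad\pi_2(a)=\lfloor4(\ln a)/\de\rfloor$$
are injective on $A$. For $A'\subset A$ and $i=1,2$, write $U_i(A')=U(\pi_iA')$ and $V_i(A')=V(\pi_iA')$. These four quantities are monotone in $A'$.

A large additive energy and a large multiplicative energy could come from disjoint parts of $A$. We exclude this by a regularization of a kind familiar from the discrete theory, see for example \cite{SW}. Suppose that passing to some subset with at least $\#A/4$ elements multiplies one of the four quantities by less than $\de^\eta$. Then replace $A$ with that subset, and repeat. The product of the four quantities lies between $1$ and $(\#A)^{24}$, so the process stops after $O(1/\eta)$ steps.

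We call the final set $A$ again, and abbreviate $n=\#A$, $U_i=U_i(A)$, $V_i=V_i(A)$. We still have
\begin{equation}\label{n}
n\gtrsim\de^{-s+\eta}.
\end{equation}

Let $u_i(a)$ and $v_i(a)$ be the numbers of sextuples with first entry $\pi_i(a)$ that are counted by $U_i$ and $V_i$, respectively. The set $A'=\{a\in A:u_i(a)<\de^\eta U_i/n\}$ satisfies
$$U_i(A')\le\sum_{a\in A'}u_i(a)<\de^\eta U_i,$$
so it has fewer than $n/4$ elements. The same is true for $v_i$. It follows that
\begin{equation}\label{correlation}
\sum_{a\in A}u_1(a)u_2(a)\ge\de^{2\eta}\frac{U_1U_2}{2n},\qquad
\sum_{a\in A}v_1(a)v_2(a)\ge\de^{2\eta}\frac{V_1V_2}{2n}.
\end{equation}

\subsubsection{First estimate}
We prove that
\begin{equation}\label{first}
U_1U_2\les\de^{-6\eta}\de^{-2s}n^5.
\end{equation}
With $r_i=r_{\pi_iA}$, we have
\begin{equation}\label{usum}
\sum_{a\in A}u_1(a)u_2(a)=\sum_{a,b,c\in A}r_1(\pi_1a-\pi_1b)^2\,r_2(\pi_2a-\pi_2c)^2.
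\end{equation}
Fix dyadic numbers $q_1,q_2\ge1$, and let $\cD_i=\{d:q_i\le r_i(d)<2q_i\}$. Then $\#\cD_i\le U_i/q_i^3$.

For $b,c\in A$, let $T_{b,c}$ be the $\de$-tube around the line $y=(x+b)/c$. Let $Y(T_{b,c})$ consist of the $\de$-squares containing the points
$$(a-b,\ a/c),\qquad a\in A,\quad\pi_1a-\pi_1b\in\cD_1,\quad\pi_2a-\pi_2c\in\cD_2.$$
These points lie on the line, and each square contains $O(1)$ of them. The set of slopes, the set of intercepts for a fixed slope, and the set of points on a fixed line are bi-Lipschitz images of subsets of $A$. They are therefore $(\de,s)$-KT sets. The union of all the shadings has $O(\#\cD_1\#\cD_2)$ squares.

We split the tubes into $O(1)$ separated families and apply Theorem \ref{DO}. The contribution of $(q_1,q_2)$ to \eqref{usum} is then
$$\les q_1^2q_2^2(\de^{-2s}n^2)^{1/3}(\#\cD_1\#\cD_2)^{2/3}\le(\de^{-2s}n^2)^{1/3}(U_1U_2)^{2/3}.$$
Summing over $q_1,q_2$ and using \eqref{correlation} proves \eqref{first}.

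\subsubsection{Second estimate}
We prove that
\begin{equation}\label{second}
V_1V_2\les\de^{-12\eta}\de^{-\kappa}n^6.
\end{equation}
Let
$$F_i(x)=\sum_{a\in A}e(x\pi_ia),\qquad F(x,y)=\sum_{a\in A}e(x\pi_1a+y\pi_2a).$$
Then $V_i=\int_0^1|F_i|^6$ and $v_i(a)=\int_0^1e(x\pi_ia)\overline{F_i(x)}|F_i(x)|^4dx$. By H\"older's inequality,
\begin{align*}
\sum_{a\in A}v_1(a)v_2(a)&\le\int_{[0,1]^2}|F(x,y)|\,|F_1(x)|^5|F_2(y)|^5\,dx\,dy\\
&\le\|F\|_{L^6([0,1]^2)}(V_1V_2)^{5/6}.
\end{align*}
Every sextuple counted by $\|F\|_6^6$ is also counted by $\E_{3,\de}(\{(a,\ln a):a\in A\})$. Theorem \ref{energy} gives $\|F\|_6^6\les\de^{-\kappa}$, and \eqref{second} follows from \eqref{correlation}.

\subsubsection{Combining the estimates}
We have $\#(\pi_1A\pm\pi_1A)\lesssim N_\de(A\pm A)$, and
$$\#(\pi_2A+\pi_2A)\lesssim N_\de(AA),\qquad\#(\pi_2A-\pi_2A)\lesssim N_\de(A/A).$$
Apply \eqref{tri1} to $\pi_1A$ and to $\pi_2A$, and multiply the results. By \eqref{n}, \eqref{first} and \eqref{second},
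$$\big(N_\de(A-A)N_\de(A/A)\big)^3\gtrsim\frac{n^{24}}{U_1U_2V_1V_2}\ges\de^{18\eta+2s+\kappa}n^{13}\gtrsim\de^{31\eta}\de^{-(11s-\kappa)}.$$
In the same way, \eqref{tri2} gives
$$\big(N_\de(A+A)N_\de(AA)\big)^5\ges\frac{n^{36}}{(U_1U_2)^2V_1V_2}\ges\de^{24\eta+4s+\kappa}n^{20}\gtrsim\de^{44\eta}\de^{-(16s-\kappa)},$$
and here the sign in each application of \eqref{tri2} may be chosen freely. Since
$$11s-\kappa=\min\{8s,6s+1\},\qquad16s-\kappa=\min\{13s,11s+1\},$$
Theorem \ref{main} follows with $\eta=\e/20$.\qed

\subsection{Proof of Corollary \ref{dim}}
Let $0<s'<s$. The $s'$-dimensional Hausdorff content of $A$ is positive. By Lemma \ref{frostman}, for every small $\de$ the set $A$ contains a $(\de,s',C)$-set, with $C$ independent of $\de$. Apply Theorem \ref{main} to this subset, use $N_\de(X\times Y)\sim N_\de(X)N_\de(Y)$, and let $\e\to0$ and $s'\to s$.\qed

\subsection{Proof of Proposition \ref{example}}
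At scale $\de$, the number $\de^{1/2}$ behaves like an element of square zero. The example is thus modeled on the dual numbers, whose sum-product behavior was studied by Hase-Liu and Sheffer \cite{HS}. Let $n=\lfloor\de^{-s/2}\rfloor$ and
$$A=\Big\{\frac pn\Big(1+\de^{1/2}\frac jn\Big):\ p,j\in\Z,\ n\le p\le\frac{3n}2,\ 0\le j<n\Big\}.$$
This set consists of $\sim n$ clusters of diameter $\sim\de^{1/2}$, with gaps $\sim1/n$ between them. Each cluster has $n$ points with spacing $\sim\de^{1/2}/n\ge\de$. So $N_\de(A)\sim n^2\sim\de^{-s}$.

An interval of length $r\in[\de^{1/2},1]$ contains $\lesssim(rn+1)n$ points. An interval of length $r\in[\de,\de^{1/2}]$ contains $\lesssim r\de^{-1/2}n+1$ points. Both quantities are $\lesssim r^sn^2$, so $A$ is a $(\de,s)$-set.

Each element of $A\pm A$ has the form $p/n+\de^{1/2}q/n^2$, with integers $|p|\lesssim n$ and $|q|\lesssim n^2$. Up to an error $O(\de)$, the elements of $AA$ and of $A/A$ are, respectively,
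$$\frac{pp'}{n^2}\Big(1+\de^{1/2}\frac{j+j'}n\Big)\qquad\text{and}\qquad\frac p{p'}\Big(1+\de^{1/2}\frac{j-j'}n\Big).$$
In all four cases there are $\lesssim n^3\sim\de^{-3s/2}$ possibilities.\qed

\end{document}
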